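\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}

\newcommand{\ho}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\divisor}{div}

\title{Chow groups, $\lambda$-rings, and regular domains}
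\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every sequence of abelian groups is the sequence of Chow groups of positive codimension of an excellent regular domain. We also characterize the $\lambda$-rings which occur as the Grothendieck ring $K_0(R)$ of a connected commutative noetherian ring $R$, with or without a bound on the dimension of $R$. All of them occur for excellent regular domains. In dimension one both results reduce to Claborn's theorem that every abelian group is a class group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Since L.~Claborn proved in 1966 that every abelian group is the class group of a Dedekind domain \cite{Claborn}, his theorem has been reproved and sharpened several times (\cite{Leedham}, \cite{Fossum}, \cite{Clark}). In higher dimensions the class group has two natural successors, the Chow groups $\CH^i(R)$ and the Grothendieck ring $K_0(R)$ of finitely generated projective modules. Each of them comes with its own realization problem. Higher class groups of commutative rings were introduced by Claborn and R.~Fossum (\cite{CF1}, \cite{CF2}). For $K_0$ there is a large supply of examples, since the vector bundles on a finite CW complex can be modelled by projective modules over a noetherian ring (\cite{Lonsted}, \cite{Swan}). For noncommutative rings one has the very general realization theorems of G.~Bergman \cite{Bergman}. Nevertheless, we know of no earlier result which says exactly what can occur for commutative noetherian rings beyond dimension one.

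This article solves both problems. For Chow groups there is no restriction at all.

\begin{theorem}\label{introchow}
Let $A_1,A_2,\ldots$ be abelian groups. There is an excellent regular domain $R$, containing any prescribed field, such that
\[ \CH^i(R)\cong A_i\qquad\mbox{for all } i\ge 1.\]
If $A_i=0$ for all $i>n$, then $R$ can be chosen of dimension $n$.
\end{theorem}

The ring $K_0(R)$ has more structure. If $\Spec R$ is connected, exterior powers and the rank make it an augmented $\lambda$-ring. A classical theorem of \cite{SGA6} states that its $\gamma$-filtration $\Gamma^\bullet$ vanishes above the dimension if $R$ is noetherian. We prove that this is the only constraint. For noetherian rings of infinite dimension its place is taken by the T-nilpotence of the augmentation ideal $I$: for every sequence $x_1,x_2,\ldots$ in $I$ some product $x_1x_2\cdots x_m$ is zero. The remaining terminology is recalled in Section 2.

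\begin{theorem}\label{introk}
Let $K$ be an augmented $\lambda$-ring with augmentation ideal $I$. Then $K$ is isomorphic to $K_0(R)$
\begin{enumerate}
\item for a connected commutative ring $R$ if and only if $\gamma_t(x)$ is a polynomial for every $x\in I$,
\item for a connected noetherian ring $R$ if and only if, in addition, $I$ is T-nilpotent,
\item for a connected noetherian ring $R$ of dimension at most $n$ if and only if $\Gamma^{n+1}K=0$.
\end{enumerate}
In (2) and (3) one can take for $R$ an excellent regular domain containing any prescribed field.
\end{theorem}

We even obtain a complete list of the finitely generated projective modules over the ring we construct (cf.\ Theorem \ref{maink}). Let us mention two consequences.

\begin{cor}
For every connected noetherian ring $A$ there is an excellent regular domain $R$, containing any prescribed field, with $\dim R\le\dim A$ and $K_0(R)\cong K_0(A)$ as $\lambda$-rings.
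\end{cor}

\begin{cor}
Every commutative graded $\QQ$-algebra $\QQ\oplus A^1\oplus\ldots\oplus A^n$ is the rational Chow ring of an excellent regular domain of dimension at most $n$.
\end{cor}

Our rings are direct limits of smooth algebras and, like those of Claborn, they are not finitely generated. The plan of starting with infinitely many variables and then discarding the superfluous primes is his; see also \cite{CF2} for a setting in higher dimensions. We carry it out with Jouanolou's device \cite{Jouanolou}. Relations are imposed by generic links \cite{HunekeUlrich} for cycles, and by universal isomorphisms in the spirit of \cite{Bergman} for projective modules. Both theorems rest on a criterion which deduces the noetherian property of the limit from T-nilpotence (Theorem \ref{noether}).

In the rings constructed for Theorem \ref{introchow} all products of cycles of positive codimension vanish. With integral coefficients the multiplication cannot be prescribed freely, as we will see at the end of Section 5, and we leave the following problem open.

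\medskip
\noindent\textbf{Question.} \textit{Which graded rings are integral Chow rings of regular domains containing a field?}

\section{$\lambda$-rings and cycle classes}

Let us first fix the terminology and collect the known results we need. All rings are commutative and nonzero. A ring is connected if its spectrum is. Regular rings are noetherian, but may have infinite dimension.

By a $\lambda$-ring we mean a special $\lambda$-ring (\cite{SGA6}, \cite{FultonLang}, \cite{Knutson}), so that $\lambda^i(x+y)$, $\lambda^i(xy)$ and $\lambda^i(\lambda^j(x))$ are given by universal polynomials in the $\lambda^l(x)$ and $\lambda^l(y)$. An augmentation is a $\lambda$-homomorphism $\varepsilon:K\to\ZZ$, and we put $I=\ker(\varepsilon)$. Homomorphisms of augmented $\lambda$-rings respect $\varepsilon$. For a connected ring $R$, the ring $K_0(R)$ is a $\lambda$-ring augmented by the rank (\cite{SGA6}, VI). As usual,
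\[ \lambda_t(x)=\sum_{i\ge0}\lambda^i(x)t^i\qquad\mbox{and}\qquad \gamma_t(x)=\sum_{i\ge0}\gamma^i(x)t^i=\lambda_{t/(1-t)}(x).\]
The ideal $\Gamma^jK$ is generated by the products $\gamma^{i_1}(x_1)\cdots\gamma^{i_s}(x_s)$ with $x_l\in I$ and $i_1+\ldots+i_s\ge j$.

\begin{defin}
An element $x$ of an augmented $\lambda$-ring $K$ is called effective if $\varepsilon(x)\ge0$ and $\lambda^i(x)=0$ for all $i>\varepsilon(x)$. We call $K$ $\gamma$-finite if $\gamma_t(y)$ is a polynomial for every $y\in I$.
\end{defin}

For $y\in I$ and an integer $r\ge0$ the definition of $\gamma_t$ gives
\[ \lambda_t(y+r)=\sum_{i\ge0}\gamma^i(y)t^i(1+t)^{r-i},\qquad \gamma_t(y)=\sum_{i\ge0}\lambda^i(y+r)t^i(1-t)^{r-i}.\]
Hence,
\begin{equation}\label{effective}
y+r\mbox{ is effective}\iff \gamma_t(y)\mbox{ is a polynomial of degree at most }r.
\end{equation}

\begin{defin}[\cite{Bass}]
An ideal $N$ of a ring is called T-nilpotent if for every sequence $x_1,x_2,\ldots$ in $N$ there is an $m$ with $x_1x_2\cdots x_m=0$.
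\end{defin}

For a regular domain $R$, the Chow group $\CH^i(R)$ is the cokernel of the divisor map
\begin{equation}\label{chowdef}
\divisor:\bigoplus_{\height\fq=i-1}\kappa(\fq)^\ast\longrightarrow\bigoplus_{\height\fp=i}\ZZ .
\end{equation}

We fix an algebraically closed field $k$. Since every field embeds into such a field, it suffices to construct our rings as $k$-algebras. Varieties are integral quasi-projective $k$-schemes, and subvarieties are closed. An affine bundle is a morphism which is Zariski locally of the form $U\times\Aff^r\to U$.

In order to treat both theories at once, we write $H(X)$ for either the Chow ring $\CH^\ast(X)$ or the ring $K_0(X)$ of a smooth variety $X$. A subvariety $V\subset X$ has a class $[V]\in H(X)$, namely its cycle class resp.\ the class of $\ho_V$. For a closed subset $W\subset X$ and $j\ge0$ we denote by
\[ F^j_W(X)\subset H(X)\]
the subgroup generated by the classes of the subvarieties $V\subset W$ with $\codim_XV\ge j$. We drop the subscript if $W=X$. Thus, $F^0(X)=H(X)$, and $F^1(X)$ is the kernel of the natural homomorphism $H(X)\to\ZZ$. We will use the following standard facts.

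\begin{itemize}
\item[(F1)] For a closed subset $W\subsetneq X$ the restriction $H(X)\to H(X\setminus W)$ is surjective with kernel $F^0_W(X)$ (\cite{Fulton}, Proposition 1.8; \cite{Quillen}, \S7).
\item[(F2)] For an affine bundle $X'\to X$ the pullback $H(X)\to H(X')$ is an isomorphism (\cite{EKM}, Theorem 57.13; \cite{Quillen}, \S7, Proposition 4.1).
\item[(F3)] If a $d$-cycle $\sum n_lV_l$ is rationally equivalent to zero on a closed subset $W\subset X$, then $\sum n_l[\ho_{V_l}]$ is an integral combination of classes of subvarieties of $W$ of dimension less than $d$ (\cite{Fulton}, Example 15.1.5). The resulting surjection from $\CH^\ast(X)$ onto the associated graded ring of $(K_0(X),F^\bullet)$ is a ring homomorphism. For a vector bundle $E$ it maps $c_i(E)$ to the class of $\gamma^i([E]-\rk E)\in F^i(X)$ (\cite{Grothendieck}, \S4; \cite{Karpenko}, \S2).
\item[(F4)] Let $E$ be a vector bundle on $X$, and let $X'$ be the bundle of flags in $E$ with successive quotients $E_1,\ldots,E_s$ of prescribed ranks. The $K_0(X)$-algebra $K_0(X')$ is generated by the elements $\lambda^i[E_l]$, $1\le i\le\rk E_l$, subject only to the relation $\prod_l\lambda_t[E_l]=\lambda_t[E]$. As a $K_0(X)$-module it is free of positive rank (\cite{SGA6}, VI, \S4).
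\end{itemize}

We end this section with a look at the classical case. An augmented $\lambda$-ring with $\Gamma^2K=0$ is just $\ZZ\oplus A$ for an abelian group $A$, with $A^2=0$ and $\gamma_t(a)=1+at$. For a Dedekind domain $R$ we get $A=\Pic(R)=\CH^1(R)$. Claborn's theorem can be proved by first finding a Krull domain with class group $A$, and then eliminating its primes of height at least two by a flat extension which preserves the class group (cf.\ \cite{Fossum}, \S14). In general, the primes to be eliminated are those whose closures support no class that we want to keep. The next section makes this precise.

\section{Direct limits of smooth algebras}

In this section we introduce the algebras from which all our examples are taken, and we give a criterion for such an algebra to be noetherian. Everything applies to both choices of $H$.

\subsection{Elementary algebras}

Recall that a variety is cellular if it has a filtration by closed subsets whose successive differences are disjoint unions of affine spaces. We only need Grassmannians and smooth projective quadrics.

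\begin{defin}
A morphism of smooth varieties is called elementary if it is a finite composition of
\begin{itemize}
\item[(a)] open immersions,
\item[(b)] affine bundles,
\item[(c)] projections $X\times Y\to X$ with $Y$ a smooth projective cellular variety.
\end{itemize}
It is called linear if only the types (a) and (b) are needed.
\end{defin}

Elementary morphisms are smooth and dominant. Both classes are closed under composition and under base change along dominant morphisms of smooth varieties.

\begin{lemma}\label{kuenneth}
Let $f:X'\to X$ be elementary, let $W\subset X$ be closed and put $W'=f^{-1}(W)$.
\begin{enumerate}
\item For a subvariety $V\subset X$ the scheme $f^{-1}(V)$ is either empty or a subvariety of the same codimension, and $f^\ast[V]=[f^{-1}(V)]$.
\item For every $j\ge0$ we have
\[ F^j_{W'}(X')\subset f^\ast F^j_W(X)+F^1(X')\cdot f^\ast F^0_W(X).\]
If $f$ is linear, then $F^j_{W'}(X')=f^\ast F^j_W(X)$.
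\item If the group $H(X)$ is finitely generated, then so is $H(X')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each assertion is stable under composition. For (2) this follows by using the inclusion for $j$ and for $0$, since $F^1$ is an ideal and is preserved by pullbacks. Thus, we can assume that $f$ has one of the three types, and (1) is then clear.

For type (a), every subvariety of $W'$ is the restriction of its closure in $W$. For type (b), every cycle on $W'$ is rationally equivalent on $W'$ to the pullback of a cycle on $W$ (\cite{Fulton}, Proposition 1.9). Together with (1) this proves the equality in (2) for Chow groups. For $K_0$ we use (F3) and descending induction on $j$.

For type (c), let $C_0=Y,C_1,\ldots,C_s$ be the closures of the cells of $Y$. The Chow groups of $W\times Y$ are generated by the cycles $V\times C_l$ with $V\subset W$ (\cite{Fulton}, Example 1.10.2). Using (F3) as before, we see that in both theories $F^j_{W'}(X')$ is generated by the classes
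\[ [V\times C_l]=pr_Y^\ast[C_l]\cdot f^\ast[V]\qquad\mbox{with }V\subset W,\quad \codim_XV+\codim_YC_l\ge j.\]
Such a class lies in $f^\ast F^j_W(X)$ if $l=0$, and in $F^1(X')\cdot f^\ast F^0_W(X)$ otherwise. This proves (2). Taking $W=X$ and $j=0$ in these descriptions gives (3).
\end{proof}

\begin{defin}
An elementary algebra is a $k$-algebra $S$ together with a presentation $S=\varinjlim S_\alpha$ over a directed set, such that the $X_\alpha=\Spec S_\alpha$ are smooth varieties and all morphisms $X_\alpha\to\Spec k$ and $X_\beta\to X_\alpha$ are elementary. The $X_\alpha$ are called the stages of $S$, and we put
\[ H(S)=\varinjlim H(X_\alpha),\qquad F^j(S)=\varinjlim F^j(X_\alpha).\]
\end{defin}

Note that $S$ is a domain and is flat over each $S_\alpha$. The groups $H(X_\alpha)$ are finitely generated by Lemma \ref{kuenneth} (3). As $K_0$ commutes with direct limits, $H(S)$ is the usual ring $K_0(S)$ in the case $H=K_0$. For Chow groups see Proposition \ref{regular} below.

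We will enlarge elementary algebras in the following way. Take a set of linear morphisms $Y_\nu\to X_{\alpha(\nu)}$, $\nu\in\Lambda$, with affine $Y_\nu$, and let $S'$ be the tensor product over $S$ of all the algebras $S\otimes_{S_{\alpha(\nu)}}\ho(Y_\nu)$. We call $S'$ the \emph{linear extension} of $S$ obtained by adjoining the $Y_\nu$.

\begin{lemma}\label{extension}
A linear extension $S'$ of $S$ is an elementary algebra. Its stages include those of $S$, and $F^j(S)\to F^j(S')$ is surjective for all $j\ge0$. The same holds for the union of a sequence $S\subset S'\subset S''\subset\ldots$ of linear extensions, and each stage of this union is a stage of some member of the sequence.
\end{lemma}

\begin{proof}
Consider the pairs $(\alpha,\Delta)$, where $\Delta\subset\Lambda$ is finite and $\alpha\ge\alpha(\nu)$ for all $\nu\in\Delta$. They form a directed set, which contains the old one as the pairs $(\alpha,\emptyset)$. Let $X_{\alpha,\Delta}$ be the fibre product over $X_\alpha$ of the pullbacks of the $Y_\nu$, $\nu\in\Delta$. These are affine varieties, and the limit of their coordinate rings is $S'$. The transition morphisms factor as
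\[ X_{\beta,\Delta'}\longrightarrow X_{\beta,\Delta}=X_\beta\times_{X_\alpha}X_{\alpha,\Delta}\longrightarrow X_{\alpha,\Delta},\]
so they are elementary. The morphism $X_{\alpha,\Delta}\to X_\alpha$ is linear, and the surjectivity follows from Lemma \ref{kuenneth} (2). For a sequence of extensions we take the union of the directed sets.
\end{proof}

\subsection{Properties of the limit}

We first check that a noetherian elementary algebra has the properties we are looking for.

\begin{prop}\label{regular}
Let $R=\varinjlim R_\alpha$ be a noetherian elementary algebra with stages $X_\alpha$. Then $R$ is an excellent regular domain, and $\CH^i(R)\cong\varinjlim\CH^i(X_\alpha)$ for all $i$.
\end{prop}

\begin{proof}
Let $\fp$ be a prime of $R_\alpha$. By Lemma \ref{kuenneth} (1), either $\fp$ generates the unit ideal at some later stage, or $\fP=\fp R$ is prime. In the second case flatness gives $\fP\cap R_\alpha=\fp$, and $(R_\alpha)_\fp\to R_\fP$ is a flat local homomorphism whose closed fibre is a field. Hence, $R_\fP$ is regular and
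\begin{equation}\label{heights}
\height(\fp R)=\height(\fp)
\end{equation}
(\cite{Matsumura}, Theorems 15.1 and 23.7). Moreover, $\kappa(\fP)$ is the union of the fields $\kappa(\fp R_\beta)$, $\beta\ge\alpha$. Every prime of $R$ arises in this way because it is finitely generated. Thus, $R$ is regular, and both groups in (\ref{chowdef}) are the direct limits of the corresponding groups for the $R_\alpha$.

These identifications are compatible with $\divisor$. Indeed, let $\fq\subset R_\alpha$ be a prime with $\fq R\ne R$, and take $a\in R_\alpha\setminus\fq$. The minimal primes over $(\fq,a)R$ are the proper ideals among the extensions of the minimal primes over $(\fq,a)$. The multiplicities agree, since a flat local homomorphism whose closed fibre is a field preserves lengths. Passing to cokernels proves the assertion about Chow groups. Excellence plays no role in the constructions, and we postpone its proof to Appendix A.
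\end{proof}

In particular, the intersection products on the stages make $\CH^\ast(R)$ a graded ring.

From now on an elementary algebra $S$ comes with a ring homomorphism $\rho:H(S)\to M$. One should think of $M$ as the ring which we want to realize. We also write $\rho$ for the induced maps $H(X_\alpha)\to M$.

\begin{defin}
A closed subset $W$ of a stage $X_\alpha$ is called negligible if $\rho(F^0_W(X_\alpha))=0$. The pair $(S,\rho)$ is called saturated if the ideal of every negligible subset of every stage generates the unit ideal of $S$.
\end{defin}

Since $\rho(1)\neq0$, a negligible subset is never the whole stage. Its preimage in any later stage is negligible by Lemma \ref{kuenneth} (2). Finite unions of negligible subsets are negligible as well.

\begin{lemma}\label{remove}
For every pair $(S,\rho)$ there is a linear extension $S'$ of $S$ such that $\rho$ factors through the surjection $H(S)\to H(S')$, and the ideal of every negligible subset of a stage of $S$ generates the unit ideal of $S'$.
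\end{lemma}

\begin{proof}
For each negligible subset $W\subset X_\alpha$ choose generators $a_1,\ldots,a_r$ of its ideal and put
\[ Y_W=\Spec S_\alpha[t_1,\ldots,t_r]/(a_1t_1+\ldots+a_rt_r-1).\]
This is an affine bundle over $X_\alpha\setminus W$ (cf.\ \cite{Jouanolou}). Let $S'$ be obtained by adjoining all the $Y_W$. The statement about ideals is clear. A stage $X_{\alpha,\Delta}$ of $S'$ is an affine bundle over the complement of a negligible subset $W'\subset X_\alpha$, namely of the union of the preimages of the sets $W\in\Delta$. By (F1) and (F2),
\[ H(X_{\alpha,\Delta})=H(X_\alpha)/F^0_{W'}(X_\alpha),\]
and $\rho$ factors through this quotient.
\end{proof}

The algebra $S'$ has new stages and new negligible subsets, so the construction has to be repeated. Consider any sequence of linear extensions to which $\rho$ descends, and assume that infinitely many of its steps are given by Lemma \ref{remove}. Then the union of the sequence is saturated, by the last statement of Lemma \ref{extension}.

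We now come to the criterion announced in the introduction.

\begin{theorem}\label{noether}
Let $(R,\rho)$ be saturated, and assume that $\rho(F^1(R))$ is contained in a T-nilpotent ideal $N\subset M$. Then $R$ is noetherian, and hence an excellent regular domain. If moreover $\rho(F^{n+1}(R))=0$, then $\dim R\le n$.
\end{theorem}

\begin{proof}
Let $\fP$ be a prime of $R$. We put $\fp_\alpha=\fP\cap R_\alpha$ and denote by $W_\alpha\subset X_\alpha$ the corresponding subvariety and by $c_\alpha$ its codimension. Let $J_\alpha\subset M$ be the ideal generated by $\rho(F^0_{W_\alpha}(X_\alpha))$. It is finitely generated because the group $H(X_\alpha)$ is. It is nonzero because $(R,\rho)$ is saturated and $\fp_\alpha R\subset\fP$.

For a transition morphism $f:X_\beta\to X_\alpha$ we have $W_\beta\subset f^{-1}(W_\alpha)$, and the latter is a subvariety of codimension $c_\alpha$. Hence $c_\beta\ge c_\alpha$, and equality implies $\fp_\beta=\fp_\alpha R_\beta$.

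\medskip
\noindent\textbf{Claim.} \textit{The numbers $c_\alpha$ are bounded.}
\medskip

Assume that they are not. Then we find $\alpha_1\le\alpha_2\le\ldots$ with $c_{\alpha_{m+1}}>\dim X_{\alpha_m}$ for all $m$. We use $m$ as a shorthand for the index $\alpha_m$. Put $j=\dim X_m+1$, so that $F^j_{W_m}(X_m)=0$. Lemma \ref{kuenneth} (2), applied to $f:X_{m+1}\to X_m$, gives
\[ F^0_{W_{m+1}}(X_{m+1})\subset F^j_{f^{-1}(W_m)}(X_{m+1})\subset F^1(X_{m+1})\cdot f^\ast F^0_{W_m}(X_m).\]
Therefore, $J_{m+1}\subset NJ_m$. As $J_{m+1}$ is finitely generated, there is a finite set $\Phi_m\subset N$ with $J_{m+1}\subset(\Phi_m)J_m$, and we obtain
\[ 0\ne J_{m+1}\subset(\Phi_1)(\Phi_2)\cdots(\Phi_m)\qquad\mbox{for all }m.\]
Thus, the tuples $(x_1,\ldots,x_m)$ with $x_l\in\Phi_l$ and $x_1\cdots x_m\ne0$ form an infinite, finitely branching tree. By K\"onig's lemma it has an infinite branch. This contradicts the T-nilpotence of $N$ and proves the claim.

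Now choose $\alpha$ with $c_\alpha$ maximal. Then $\fp_\beta=\fp_\alpha R_\beta$ for all $\beta\ge\alpha$, so $\fP=\fp_\alpha R$ is finitely generated. By Cohen's theorem (\cite{Matsumura}, Theorem 3.4) $R$ is noetherian, and Proposition \ref{regular} applies. If $\rho(F^{n+1}(R))=0$, then $J_\alpha\ne0$ forces $c_\alpha\le n$, and $\height(\fP)\le n$ follows from (\ref{heights}).
\end{proof}

\section{The Chow groups of regular domains}

In this section we take $H=\CH^\ast$ and prove Theorem \ref{introchow}. It is independent of Section 5.

\subsection{Generators and relations}

The generators are supplied by the affine quadrics
\[ Q_{2i}=\{x_1y_1+\ldots+x_iy_i=z(1-z)\}\subset\Aff^{2i+1},\qquad i\ge1.\]
Let $Z\subset Q_{2i}$ be the subvariety $\{x_1=\ldots=x_i=z=0\}\cong\Aff^i$, and let $e\in\CH^i(Q_{2i})$ be its class. The following computation is well known.

\begin{lemma}\label{quadric}
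For every smooth variety $X$ the projection $X\times Q_{2i}\to X$ is elementary, and $\CH^\ast(X\times Q_{2i})=\CH^\ast(X)[e]/(e^2)$.
\end{lemma}

\begin{proof}
We have $Q_{2i}=\overline Q\setminus Q'$, where $\overline Q$ is the projective quadric $\sum x_ly_l=z(w-z)$ and $Q'$ is its hyperplane section $w=0$. Both are smooth and cellular in every characteristic. This gives the first assertion.

Write $h$ for the hyperplane class and $l_j$ for the class of a linear subspace of dimension $j$, where $l_i$ is represented by the closure of $Z$. The Chow groups of $\overline Q$ have the basis $h^j,l_j$ with $0\le j\le i$, and those of $Q'$ have the basis $h^j,l_j$ with $0\le j\le i-1$. The same elements are bases of $\CH^\ast(X\times\overline Q)$ resp.\ $\CH^\ast(X\times Q')$ over $\CH^\ast(X)$ (\cite{EKM}, \S\S66 and 68). The pushforward from $Q'$ to $\overline Q$ maps $h^j$ to $h^{j+1}$ and $l_j$ to $l_j$. By (F1), the elements $1$ and $e=l_i|_{Q_{2i}}$ form a basis of $\CH^\ast(X\times Q_{2i})$. Finally, $e^2$ lies in $\CH^{2i}(Q_{2i})=0$.
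\end{proof}

To impose a relation $[T_1]+\ldots+[T_s]=0$ we cannot simply remove the union of the $T_l$, as this would kill each summand. We first replace the union by its generic link (cf.\ \cite{HunekeUlrich}), which is irreducible.

\begin{lemma}\label{link}
Let $T_1,\ldots,T_s$ be distinct subvarieties of codimension $i\ge1$ of a smooth affine variety $X$, where $s\ge1$. There are an integer $q$ and a subvariety $L\subset X\times\Aff^q$ of codimension $i$ such that
\[ [L]=-\sum_{l=1}^s[T_l\times\Aff^q]\qquad\mbox{in }\CH^i(X\times\Aff^q).\]
\end{lemma}

\begin{proof}
Let $a_1,\ldots,a_r$ generate the radical ideal of $T=\bigcup T_l$. We put $q=ir$, denote the coordinates on $\Aff^q$ by $u_{\mu\nu}$, and consider the zero scheme $D\subset X\times\Aff^q$ of the functions
\[ b_\mu=u_{\mu1}a_1+\ldots+u_{\mu r}a_r,\qquad 1\le\mu\le i.\]
Over $X\setminus T$ the scheme $D$ is a vector subbundle of corank $i$. Let $L$ be its closure. The components of $D$ are $L$ and the $T_l\times\Aff^q$, and all of them have codimension $i$. Hence, the cycle of $D$ represents the top Chern class of the trivial bundle of rank $i$, which is zero (\cite{Fulton}, Proposition 14.1).

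It remains to see that all multiplicities are one. This is clear for $L$. The local ring of $X$ at the generic point of $T_l$ is regular of dimension $i$, and its maximal ideal $\mathfrak m$ is generated by the $a_\nu$. If $\kappa$ is its residue field, the cotangent space at the generic point of $T_l\times\Aff^q$ is $(\mathfrak m/\mathfrak m^2)\otimes_\kappa\kappa(u_{\mu\nu})$. The $b_\mu$ are $i$ generic linear combinations of a spanning set of this $i$-dimensional space, so they form a basis. By Nakayama's lemma they generate the maximal ideal.
\end{proof}

\subsection{Realization of Chow groups}

\begin{proof}[Proof of Theorem \ref{introchow}]
Let $M=\ZZ\oplus\bigoplus_{i\ge1}A_i$ be the graded ring in which the ideal $N=\bigoplus_{i\ge1}A_i$ has square zero. Let $G$ be the set of triples $g=(i,a,m)$ with $i\ge1$, $a\in A_i$ and $m\in\mathbb N$. We call $i$ the degree and $a$ the value of $g$. For each $g$ take a copy $(Q_g,Z_g,e_g)$ of $(Q_{2i},Z,e)$, and put
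\[ B=k[t_1,t_2,\ldots]\otimes\bigotimes_{g\in G}\ho(Q_g).\]
By Lemma \ref{quadric} this is an elementary algebra with stages $\Aff^q\times\prod_{g\in\Delta}Q_g$ for finite $\Delta\subset G$, and
\[ H(B)=\ZZ[e_g\mid g\in G]/(e_g^2\mid g\in G).\]
Sending $e_g$ to the value of $g$ defines a surjective homomorphism of graded rings $\rho:H(B)\to M$. Its kernel is the ideal generated by
\begin{itemize}
\item[(i)] the products $e_ge_{g'}$ with $g\ne g'$,
\item[(ii)] the sums $\sum_{g\in\Delta}e_g$, where $\Delta$ is a nonempty finite set of indices of the same degree whose values add up to zero.
\end{itemize}
Indeed, modulo (ii) we have $e_{(i,a,m)}=-e_{(i,-a,m')}$ for all $m'\ne m$, so $e_{(i,a,m)}$ is independent of $m$. The sets $\Delta$ with three elements then show that it is additive in $a$. This gives an inverse to the map induced by $\rho$ on the quotient by (i) and (ii).

Each of these generators is, up to sign, the class of a negligible subvariety. For (i), note that on the stage $Q_g\times Q_{g'}$ the map $\rho$ vanishes in all degrees exceeding the degrees of both $g$ and $g'$. Hence, $Z_g\times Z_{g'}$ is negligible. For (ii), let $i$ be the common degree, and apply Lemma \ref{link} to $X=\prod_{g\in\Delta}Q_g$ and the preimages of the $Z_g$. We get a subvariety $L$ of the stage $X\times\Aff^q$ with $[L]=-\sum_{g\in\Delta}e_g$, so that $\rho[L]=0$. On this stage $\rho$ vanishes in all degrees greater than $i$, so it also kills the classes of the proper subvarieties of $L$. Thus, $L$ is negligible.

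Now we apply Lemma \ref{remove} countably many times and take the union. The result is a saturated pair $(R,\rho)$ with surjections
\[ H(B)\longrightarrow H(R)\stackrel{\rho}{\longrightarrow}M.\]
A negligible subvariety has empty preimage in some stage of $R$. Hence, the elements (i) and (ii) vanish in $H(R)$, and $H(R)\cong M$. Since $N^2=0$, Theorem \ref{noether} shows that $R$ is an excellent regular domain, and $\CH^i(R)\cong A_i$ by Proposition \ref{regular}.

If $A_i=0$ for $i>n$, the same theorem gives $\dim R\le n$. To obtain equality we replace $R$ by a polynomial ring over $R$ in $n-\dim R$ variables. This is a noetherian linear extension, and it has the same Chow groups by (F2) and Proposition \ref{regular}.
\end{proof}

\section{$\lambda$-rings and $K_0(R)$}

In the last section we take $H=K_0$ and classify the Grothendieck rings. We begin with the restriction imposed by the noetherian property. No regularity is needed here.

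\begin{prop}\label{tnilpotent}
For a connected noetherian ring $R$ the augmentation ideal of $K_0(R)$ is T-nilpotent.
\end{prop}

\begin{proof}
Let $x_1,x_2,\ldots$ be elements of rank zero, and write $x_m=[P_m]-r_m$ with $P_m$ projective of rank $r_m$. We construct closed subsets $\Spec R=Z_0\supset Z_1\supset\ldots$ as follows. If $Z_{m-1}$ is not empty, it has finitely many generic points, and $P_m$ becomes free over the semilocalization of $R$ at these primes. Clearing denominators, we find a homomorphism $\varphi_m:R^{r_m}\to P_m$ which is an isomorphism at each of them. Put
\[ Z_m=Z_{m-1}\cap\supp(\coker\varphi_m)\subsetneq Z_{m-1}.\]
As $R$ is noetherian, we arrive at $Z_m=\emptyset$ for some $m$.

Regard $\varphi_l$ as a complex $C_l$ in degrees $-1$ and $0$. At any prime of $R$ one of $\varphi_1,\ldots,\varphi_m$ is surjective, hence bijective, so one of the $C_l$ is contractible there. Thus, $C_1\otimes\ldots\otimes C_m$ is an exact bounded complex of finitely generated projective modules, and its class $x_1\cdots x_m$ is zero.
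\end{proof}

We can now state the full version of Theorem \ref{introk}.

\begin{theorem}\label{maink}
An augmented $\lambda$-ring $K$ is isomorphic to $K_0(R)$
\begin{enumerate}
\item for a connected ring $R$ if and only if $K$ is $\gamma$-finite,
\item for a connected noetherian ring $R$ if and only if $K$ is $\gamma$-finite and $I$ is T-nilpotent,
\item for a connected noetherian ring $R$ with $\dim R\le n$ if and only if $\Gamma^{n+1}K=0$.
\end{enumerate}
In each case $R$ can be chosen to be a domain containing $k$, excellent and regular in the cases (2) and (3), such that $P\mapsto[P]$ is a bijection from the isomorphism classes of finitely generated projective $R$-modules onto the effective elements of $K$.
\end{theorem}

Let us draw the consequences before turning to the proof. The first one follows by using both directions of (2) and (3).

\begin{cor}
For every connected noetherian ring $A$ there is an excellent regular domain $R\supset k$ with $\dim R\le\dim A$ and $K_0(R)\cong K_0(A)$ as $\lambda$-rings.
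\end{cor}

So the $\lambda$-ring $K_0$ detects neither singularities nor the characteristic.

\begin{cor}\label{rational}
Let $A=\bigoplus_{i\ge0}A^i$ be a commutative graded $\QQ$-algebra with $A^0=\QQ$ such that $A^{>0}$ is T-nilpotent. There is an excellent regular domain $R\supset k$ with $\CH^\ast(R)\otimes\QQ\cong A$ as graded rings. If $A^i=0$ for $i>n$, one can achieve $\dim R\le n$.
\end{cor}

\begin{proof}
There is a unique $\lambda$-ring structure on $A$ whose Adams operations $\psi^m$ act on $A^i$ by $m^i$ (\cite{Knutson}, Chapter I). It is given by
\[ \lambda_s(x)=\exp\Big(\sum_{m\ge1}(-1)^{m-1}\psi^m(x)\frac{s^m}{m}\Big),\]
and $K=\ZZ\oplus A^{>0}$ is an augmented $\lambda$-subring. For $x\in A^i$ with $i\ge1$, the substitution $s=t/(1-t)$ yields
\[ \gamma_t(x)=\exp\big(p_i(t)x\big),\qquad p_i(t)=\Big(t(1-t)\frac{d}{dt}\Big)^{i-1}t.\]
Here $p_i$ is a polynomial of degree $i$, and $x$ is nilpotent. Since $\gamma_t$ turns sums into products, $K$ is $\gamma$-finite and $\Gamma^jK\subset A^{\ge j}$. The proof of Theorem \ref{maink} provides a noetherian elementary algebra $R$ with $K_0(R)\cong K$ and with the required bound on the dimension. On each stage the Chern character is a ring isomorphism $K_0\otimes\QQ\cong\CH^\ast\otimes\QQ$, under which $\psi^m$ acts in degree $i$ by $m^i$ (cf.\ \cite{Fulton}, Example 15.2.16). Passing to the limit and comparing eigenspaces proves the assertion.
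\end{proof}

\begin{proof}[Proof of Theorem \ref{maink}]
\textit{Step 1:} The conditions are necessary. Every element of rank zero in $K_0(R)$ has the form $[P]-\rk P$, and $[P]$ is effective. By (\ref{effective}), $K_0(R)$ is $\gamma$-finite. The additional condition in (2) is Proposition \ref{tnilpotent}. The vanishing of $\Gamma^{n+1}K_0(R)$ for a noetherian ring of dimension at most $n$ is proved in \cite{SGA6}, VI, Th\'eor\`eme 6.9 (see also \cite{FultonLang}, V, \S3).

Note that $\Gamma^{n+1}K=0$ implies that $K$ is $\gamma$-finite and $I^{n+1}=0$. For the converse we can therefore assume in all three cases that $K$ is $\gamma$-finite, and one construction will serve for all of them.

\textit{Step 2:} We construct generators. Let $x\in K$ be effective with $d=\varepsilon(x)\ge1$. By (\ref{effective}) there is an $e\ge1$ such that $x'=(d-x)+e$ is effective. Let $\Gr_x$ be the Grassmannian of $d$-dimensional subspaces of $k^{d+e}$, with tautological subbundle $U$ and quotient bundle $U'$. The polynomials $\lambda_t(x)$ and $\lambda_t(x')$ have degrees at most $d$ and $e$, and their product is $(1+t)^{d+e}$. By (F4) there is a ring homomorphism
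\[ K_0(\Gr_x)\longrightarrow K\qquad\mbox{with}\quad\lambda^i[U]\longmapsto\lambda^i(x),\quad\lambda^i[U']\longmapsto\lambda^i(x')\quad\mbox{for all }i\ge0.\]

Choose an affine bundle $E_x\to\Gr_x$ with $E_x$ affine \cite{Jouanolou}, for instance the variety of idempotent matrices of size $d+e$ and rank $d$. Then $B=\bigotimes_x\ho(E_x)$ is an elementary algebra whose stages are the finite products of the $E_x$. By (F2) and (F4) we have $K_0(B)=\bigotimes_xK_0(\Gr_x)$, and we obtain a ring homomorphism
\[ \rho:K_0(B)\longrightarrow K.\]
It respects the augmentations, as one sees on the generators. By the universal formulas, the elements $y$ with $\rho(\lambda^i(y))=\lambda^i(\rho(y))$ for all $i$ form a $\lambda$-subring. This subring contains the classes of all tautological bundles, so $\rho$ is a $\lambda$-homomorphism. Every effective element of $K$ is the image of the class of a projective $B$-module, since the only effective element of augmentation zero is $0$. As $K$ is $\gamma$-finite, (\ref{effective}) shows that $\rho$ is surjective.

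\textit{Step 3:} We compare the filtrations. The Chow ring of a stage $X$ of $B$ is that of a product of Grassmannians, and is therefore generated by Chern classes of vector bundles. By (F3), every element of $F^j(X)$ is congruent modulo $F^{j+1}(X)$ to an element of $\Gamma^jK_0(X)$. Descending induction on $j$ gives $F^j(X)\subset\Gamma^jK_0(X)$, and hence
\begin{equation}\label{filtrations}
\rho(F^j(B))\subset\Gamma^jK\qquad\mbox{for all }j.
\end{equation}

\textit{Step 4:} Next, we impose relations. Let $S$ be any elementary algebra with a homomorphism of augmented $\lambda$-rings $\rho:K_0(S)\to K$. Consider a pair of vector bundles $P,Q$ on a stage $X$ with $\rho[P]=\rho[Q]$. They have the same rank. The bundle $\Isom(P,Q)$ of isomorphisms from $P$ to $Q$ is a nonempty open subset of the total space of $\mathcal Hom(P,Q)$, and it is affine over $X$. Thus, it is an affine variety with a linear morphism to $X$. We use the following lemma, which is proved in Appendix B.

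\begin{lemma}\label{isom}
Let $P$ and $Q$ be vector bundles of the same rank on a smooth variety $X$. Then $K_0(X)\to K_0(\Isom(P,Q))$ is surjective, and its kernel is the ideal generated by the elements $\lambda^i[P]-\lambda^i[Q]$, $i\ge1$.
\end{lemma}

Let $S'$ be the linear extension obtained by adjoining $\Isom(P,Q)$ for all stages and all isomorphism classes of such pairs. Applying the lemma successively to the factors of a stage of $S'$, we see that the kernel of $K_0(S)\to K_0(S')$ is generated by the elements $\lambda^i[P]-\lambda^i[Q]$ for these pairs. They are killed by the $\lambda$-homomorphism $\rho$. Hence, $\rho$ factors through $K_0(S')$.

\textit{Step 5:} Starting with $(B,\rho)$, we alternate the construction of Step 4 with that of Lemma \ref{remove}. At each step the map between the Grothendieck rings is a surjective homomorphism of augmented $\lambda$-rings, so the induced map to $K$ is again such a homomorphism. Let $R$ be the union of this sequence. Then $(R,\rho)$ is saturated, and every effective element of $K$ is the image of the class of a projective $R$-module. In particular, $\rho:K_0(R)\to K$ is surjective.

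Let $P$ and $Q$ be finitely generated projective $R$-modules with $\rho[P]=\rho[Q]$. They come from vector bundles on a stage of some member of the sequence, and these bundles become isomorphic at the next application of Step 4. Hence $P\cong Q$. This shows that $\rho$ is injective, and it also proves the statement about projective modules. Thus, (1) holds.

If $I$ is T-nilpotent, Theorem \ref{noether} with $N=I$ shows that $R$ is an excellent regular domain, which proves (2). Finally, Lemma \ref{extension} and (\ref{filtrations}) give
\[ \rho(F^{n+1}(R))=\rho(F^{n+1}(B))\subset\Gamma^{n+1}K,\]
so (3) follows from the last part of Theorem \ref{noether}.
\end{proof}

\noindent\textbf{Remark.} The three cases of the theorem are really different. Consider
\[ K=\ZZ[\eta_1,\eta_2,\ldots]/(\eta_1^2,\eta_2^2,\ldots)=\varinjlim K_0\big((\mathbb P^1)^m\big),\]
where $1+\eta_l$ is the class of $\ho(1)$ on the $l$-th factor. This $\lambda$-ring is $\gamma$-finite, but it is not the Grothendieck ring of a noetherian ring because $\eta_1\cdots\eta_m\ne0$ for all $m$. The monomials $\eta_{l_1}\cdots\eta_{l_r}$ with $l_1<\ldots<l_r$ and $r>l_1$ span an ideal. It is stable under the Adams operations and has a torsion-free quotient, so it is a $\lambda$-ideal. The augmentation ideal of the quotient is T-nilpotent, since an element of it involving only $\eta_1,\ldots,\eta_m$ is annihilated by its $m$-th power. It is not nilpotent, since $\eta_m\cdots\eta_{2m-1}\ne0$. Thus, the quotient is the Grothendieck ring of a regular domain, but of no noetherian ring of finite dimension.

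\medskip
We close by showing that Corollary \ref{rational} fails with integral coefficients. Assume that the characteristic of $k$ is not two. On the Chow rings modulo $2$ of smooth varieties, the first Steenrod operation is a derivation of degree one which commutes with pullbacks and squares divisor classes \cite{Brosnan}. It therefore acts on every direct limit of such rings. A relation $xy=uv$ between divisor classes then forces
\[ xy(x+y+u+v)\equiv0\pmod 2.\]
This does not hold in the quotient of $\ZZ[x,y,u,v]/(xy-uv)$ by the elements of degree greater than three, so this graded ring is not a direct limit of Chow rings of smooth varieties under pullbacks. We do not know a complete list of such obstructions, which is what the question in the introduction asks for.

\begin{appendix}

\section{Excellence of the limit}

Here we finish the proof of Proposition \ref{regular}. We use the theorem of M.~Andr\'e \cite{Andre} in the following form: a flat local homomorphism of noetherian local rings with quasi-excellent source and geometrically regular closed fibre is regular.

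\begin{lemma}[cf.\ Proposition \ref{regular}]
A noetherian elementary algebra $R=\varinjlim R_\alpha$ is excellent.
\end{lemma}

\begin{proof}
We have seen that $R$ is regular, so it is universally catenary. Each $R_\alpha\to R$ is a homomorphism of noetherian rings which is a direct limit of smooth homomorphisms, and is therefore regular. A finitely generated $R$-algebra has the form $C=C_\alpha\otimes_{R_\alpha}R$ with $C_\alpha$ finitely generated over some $R_\alpha$. The map $C_\alpha\to C$ is regular as well. Hence, the regular locus of $C$ is the preimage of that of $C_\alpha$ (\cite{Matsumura}, Theorem 23.7), and is open.

It remains to treat the formal fibres. Let $\fQ\subset\fP$ be primes of $R$, let $\widehat R$ be the completion of $R_\fP$, and let $L$ be a finite field extension of $\kappa(\fQ)$. For large $\alpha$ we have $\fP=\fp R$ and $\fQ=\fq R$ with primes $\fp,\fq$ of $R_\alpha$, and $L=L_\alpha\otimes_{\kappa(\fq)}\kappa(\fQ)$ with a finite field extension $L_\alpha$ of $\kappa(\fq)$. The closed fibre of the flat local homomorphism $(R_\alpha)_\fp\to\widehat R$ is $\kappa(\fP)$, which is geometrically regular over $\kappa(\fp)$ because $R_\alpha\to R$ is regular. By Andr\'e's theorem, $\widehat R\otimes_{R_\alpha}L_\alpha$ is a regular ring. Since $\kappa(\fQ)$ is a localization of $R\otimes_{R_\alpha}\kappa(\fq)$, the ring $\widehat R\otimes_RL$ is a localization of $\widehat R\otimes_{R_\alpha}L_\alpha$. Thus, it is regular too.
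\end{proof}

\section{Grothendieck rings of bundles of isomorphisms}

Lemma \ref{isom} is a standard application of the splitting principle. We include the argument because the exact form of the kernel matters for us.

\begin{proof}[Proof of Lemma \ref{isom}]
Let $r$ be the common rank, put $Y=\Isom(P,Q)$, and let $\mathfrak c\subset K_0(X)$ be the ideal generated by the $\lambda^i[P]-\lambda^i[Q]$. As $P$ and $Q$ become isomorphic on $Y$, there is a homomorphism
\[ \theta:K_0(X)/\mathfrak c\longrightarrow K_0(Y).\]
Denote by $\Fl(P)$ and $\Fl(Q)$ the bundles of complete flags, and by $L_1,\ldots,L_r$ resp.\ $M_1,\ldots,M_r$ the successive quotients of the universal flags. A point of $Y\times_X\Fl(P)$ is the same as a flag in $P$, a flag in $Q$, and an isomorphism carrying the first to the second. Passing to the induced isomorphisms of the quotients makes $Y\times_X\Fl(P)$ an affine bundle over the fibre product of the $\Isom(L_j,M_j)$ over $\Fl(P)\times_X\Fl(Q)$.

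Each $\Isom(L_j,M_j)$ is the complement of the zero section in a line bundle. By (F1) and (F2), passing to it divides $K_0$ by the ideal generated by $[L_j]-[M_j]$. Writing $\sigma_i$ for the elementary symmetric polynomials, we conclude from (F4) that
\begin{eqnarray*}
K_0(Y\times_X\Fl(P))&=&\frac{K_0(X)[l_1,\ldots,l_r,m_1,\ldots,m_r]}{\big(\sigma_i(l)-\lambda^i[P],\;\sigma_i(m)-\lambda^i[Q],\;l_j-m_j\big)}\\[1mm]
&=&\big(K_0(X)/\mathfrak c\big)\otimes_{K_0(X)}K_0(\Fl(P)).
\end{eqnarray*}
On the other hand, (F4) applied over $Y$ identifies the left hand side with $K_0(Y)\otimes_{K_0(X)}K_0(\Fl(P))$. Thus, $\theta$ becomes an isomorphism after tensoring with a free $K_0(X)$-module of positive rank, and is therefore an isomorphism.
\end{proof}

\end{appendix}

\end{document}
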